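\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\allowdisplaybreaks[1]

\newcommand{\IR}{\mathbb{R}}
\newcommand{\Id}{\mathrm{d}}
\newcommand{\IL}{\mathsf{L}}
\newcommand{\C}{\mathsf{C}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\Rm}{\mathrm{R}}
\newcommand{\Cc}{\mathsf{C}^{\infty}_{\mathrm{c}}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\curl}{\mathrm{curl}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title[Optimal regularity of metrics of bounded curvature]{The endpoint Calder\'on--Zygmund inequality and the optimal regularity of metrics of bounded curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

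\begin{abstract}
A Riemannian metric of bounded curvature is of class $\W^{2,p}$ in harmonic coordinates for every $p<\infty$. It is an old question whether other coordinates make it $\C^{1,1}$. We show that the answer is negative in every dimension $m\geq 2$ and every signature, even if the curvature is continuous. On Riemannian surfaces we determine the optimal regularity: there are always coordinates in which the first derivatives of the metric have a modulus of continuity of order
$$
t\,\frac{\log(1/t)}{\log\log(1/t)},
$$
and this order cannot be improved. Harmonic coordinates do not attain it in general. Both results come from studying the Calder\'on--Zygmund inequality at $p=\infty$ modulo changes of coordinates.
\end{abstract}

\maketitle

\section{Introduction}

Let $g$ be a possibly nonsmooth metric with bounded curvature tensor on an $m$-manifold. Riemannian metrics of this kind are the limits in the Cheeger--Gromov compactness theorem. By a theorem of Nikolaev \cite{Nik,BN}, they also describe the manifolds with two-sided curvature bounds in the sense of Alexandrov. Every $\C^{1,1}$ metric has locally bounded curvature, and we are concerned with the converse:

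\begin{itemize}
\item \emph{Problem 1: Is every Riemannian metric of bounded curvature of class $\C^{1,1}$ in suitable local coordinates?}
\item \emph{Problem 2: Is this true for Lorentzian metrics?}
\item \emph{Problem 3: If not, what is the best regularity that a choice of coordinates can guarantee?}
\end{itemize}

Let us recall what is known. Harmonic coordinates are optimal on the H\"older scale \cite{DK}. In these coordinates, a Riemannian metric of bounded curvature is $\W^{2,p}$ for all $p<\infty$, hence $\C^{1,\alpha}$ for all $\alpha<1$; see \cite{JK,Nik,Pe,GW}. More precisely, its second derivatives are locally of bounded mean oscillation (see \cite[Chapter 3]{T1}, and also \cite{AKKLT}). Thus, writing $\osc(F,t)$ for the modulus of continuity of $F$, one has locally
\begin{equation}\label{harm}
\|\partial^2g\|_{p}=O(p),\qquad \osc(\partial g,t)=O\big(t\log(1/t)\big).
\end{equation}
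Peters \cite{Pe} showed that $g$ need not be $\C^{1,1}$ in harmonic coordinates. This does not exclude other coordinates, and Problem 1 has remained a folklore question; see Kapovitch and Lytchak \cite{KL}. Problem 2 arises in the work of Reintjes and Temple on regularity singularities in general relativity \cite{RT1}. In any signature, they raise a Lipschitz metric of bounded curvature to $\W^{2,p}$, for any given $p<\infty$, by a change of coordinates \cite{RT2}. Their method does not reach $p=\infty$.

These problems are related to the paper \cite{GP} of G\"uneysu and Pigola. They trace several questions on Sobolev spaces over noncompact manifolds back to a single estimate, the \emph{Calder\'on--Zygmund inequality}
$$
(\mathrm{CZ}(p))\qquad \|\mathrm{Hess}(u)\|_p\leq C_1\|u\|_p+C_2\|\Delta u\|_p,\qquad 1<p<\infty.
$$
They prove it by gluing Euclidean estimates on small balls, and they violate it, on a surface of unbounded curvature, by ever finer oscillations which the Hessian detects and the Laplacian does not. (See \cite{HW} for recent progress at finite $p$.) The exponent $p=\infty$ is excluded there, since $\mathrm{CZ}(\infty)$ already fails in the plane \cite{dLM}.

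It is this exponent which governs Problems 1--3. For $g=\mathrm{e}^{2u}(\Id x_1^2+\Id x_2^2)$, a curvature bound is a bound on $\Delta u$, and a $\C^{1,1}$ bound is a bound on $\mathrm{Hess}(u)$. So we have to decide \emph{how much of the failure of $\mathrm{CZ}(\infty)$ can be repaired by a diffeomorphism}. Our lower and upper bounds for this question also involve oscillation and gluing, respectively. They meet at the function
$$
\omega(t):=t\,\frac{\log(1/t)}{\log\log(1/t)},\qquad 0<t\leq 1/100 .
$$

Our first main result answers Problems 1 and 2 in the negative. Here $\Rm(g)$ is the covariant curvature tensor, and norms on $M$ refer to a fixed smooth Riemannian metric.

\begin{Theorem}\label{counter}
Let $(M,g_0)$ be a closed smooth pseudo-Riemannian manifold of dimension $m\geq2$, and let $\varepsilon>0$.\\
\emph{a)} There are smooth metrics $g_j$ of the same signature as $g_0$, with
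\begin{equation}\label{close}
\|g_j-g_0\|_{\C^1}\leq\varepsilon,\qquad \|\Rm(g_j)-\Rm(g_0)\|_\infty\leq\varepsilon,
\end{equation}
which converge in $\W^{2,p}$, for all $p<\infty$, to a metric $g$ of bounded curvature with the following property. There is no chart, on any nonempty open subset of $M$, in which the coefficients $\tilde g$ of $g$ satisfy
\begin{equation}\label{better}
\osc(\partial\tilde g,t)=o(\omega(t))\ \text{ as $t\to0$}\qquad\text{or}\qquad \|\partial^2\tilde g\|_p=o(p)\ \text{ as $p\to\infty$}.
\end{equation}
In particular, $g$ is not $\C^{1,1}$ in any chart.\\
\emph{b)} There is also a metric $g$, approximable in the same way, whose curvature tensor is continuous and which is not $\C^{1,1}$ in any chart.
\end{Theorem}

Thus the first estimate in (\ref{harm}) is optimal among all coordinate systems, in every dimension. On surfaces, the second one is not:

\begin{Theorem}\label{optimal}
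Let $g$ be a Riemannian metric of bounded curvature on a surface. Then around every point there is a chart in which the coefficients $\tilde g$ of $g$ are $\C^1$ and satisfy $\osc(\partial\tilde g,t)=O(\omega(t))$.
\end{Theorem}

Together, the two theorems identify the optimal modulus in Problem 3 for Riemannian surfaces. For $m\geq3$ we do not determine it: Theorem \ref{counter} and (\ref{harm}) locate it up to a factor $\log\log(1/t)$.

Let us comment on the proofs and their sources. A regular chart produces an equally regular solution of a planar equation $\curl(v)=f+w$, where $f$ is essentially the curvature and $w$ is H\"older continuous. This is a consequence of the transformation law of the Christoffel symbols, and is related to the Riemann-flat condition of \cite{RT1}. Preiss \cite{Pr} and McMullen \cite{McM} proved that $\curl(v)=f$, equivalently the divergence equation, need not have a Lipschitz solution for bounded $f$; this is closely tied to Ornstein's non-inequality \cite{Or}. Once the reduction is made, their result suffices for a qualitative counterexample. To get the rates in (\ref{better}) we use an explicit pattern of thin strips, in the spirit of \cite{BK,McM} and of the laminates in \cite{CFM}. Quantitative lower bounds in Ornstein's non-inequality were studied in \cite{KW}.

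Theorem \ref{optimal} rests on a substitute for $\mathrm{CZ}(\infty)$, Proposition \ref{endpoint}: \emph{after an infinitesimal change of coordinates, any one prescribed linear combination of the second derivatives of the metric is bounded by the Laplacian}. We apply it scale by scale, to make each new contribution to $\partial^2g$ almost orthogonal to the sum of the previous ones. Orthogonal increments are a familiar device in Nash-type constructions; see for instance \cite{Tao}. That a nonlinear choice of solution can beat the elliptic one at an endpoint is known from Bourgain and Brezis \cite{BB}.

Section \ref{setting} fixes the notation. Section \ref{cons} contains the reduction to the planar equation. In Section \ref{positive} we prove the endpoint inequality and Theorem \ref{optimal}, and in Section \ref{model} we prove Theorem \ref{counter}. Section \ref{appl} gives applications to pinched spheres and to spacetimes. An appendix provides the fundamental solutions used in Section \ref{positive}.

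\section{Setting and notation}\label{setting}

We write $\B_r$ for the Euclidean ball of radius $r$ about the origin, $\partial^kF$ for the array of the $k$-th derivatives of $F$, and
$$
\osc(F,t):=\sup\{|F(x)-F(y)|:\ |x-y|\leq t\},
$$
where $x,y$ range over the domain of $F$. We put $\|F\|_p=\infty$ if the distribution $F$ is not in $\IL^p$. From now on
$$
\Delta:=\partial_1^2+\partial_2^2,\qquad \curl(v):=\partial_1v_2-\partial_2v_1,
$$
both in the sense of distributions. Constants $C$ may change from line to line.

A \emph{metric} is a nondegenerate symmetric $2$-tensor which is locally $\C^{1,\alpha}$ in a given $\C^{2,\alpha}$ atlas, for some $0<\alpha<1$. Its Christoffel symbols and curvature are
\begin{align}
\Gamma_{ki,j}&=\tfrac12(\partial_kg_{ij}+\partial_ig_{kj}-\partial_jg_{ki}),\nonumber\\
\Rm_{ijkl}&=\tfrac12(\partial_j\partial_kg_{il}+\partial_i\partial_lg_{jk}-\partial_i\partial_kg_{jl}-\partial_j\partial_lg_{ik})+q_{ijkl}(g,\partial g),\label{curv}
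\end{align}
where $q$ is smooth in $g$ and quadratic in $\partial g$. The distribution $\Rm$ transforms as a tensor under $\C^2$ changes of coordinates, as one sees by smooth approximation. We say that $g$ has \emph{bounded curvature} if $\Rm\in\IL^\infty_{\mathrm{loc}}$.

A \emph{chart} is any $\C^1$ diffeomorphism $\Phi$ from an open set onto an open subset of $\IR^m$ which is $\W^{2,1}_{\mathrm{loc}}$ in the given atlas. We write $\tilde g:=\Phi_*g$. This includes the $\C^{1,1}$ and $\W^{2,p}$ transformations of \cite{RT1,RT2}. In the Riemannian case, allowing arbitrary homeomorphisms would not affect Theorem \ref{counter}, because a distance preserving homeomorphism between $\C^{1,\alpha}$ Riemannian metrics is a $\C^{2,\alpha}$ diffeomorphism \cite{CH,T2}.

We use the following classical facts on the plane \cite[Chapters 4 and 9]{GT}. The Newtonian potential $u$ of a bounded, compactly supported $f$ solves $\Delta u=f$ and lies in $\W^{2,p}_{\mathrm{loc}}$ for all $p<\infty$. It is $\C^2$ on any open set where $f$ is H\"older continuous. Moreover, the Euclidean $\mathrm{CZ}(3)$ and the Sobolev embedding give
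\begin{equation}\label{cz3}
\|V\|_{\C^1}+\|\partial^2V\|_3\leq C\|\Delta V\|_\infty\qquad\text{for all }V\in\Cc(\B_1).
\end{equation}

\section{Consequences of the existence of a regular chart}\label{cons}

We first isolate a quantity on which changes of coordinates have only a lower order effect. Repeated indices are summed in this section.

\begin{Lemma}\label{invariant}
Let $g$ be a $\C^{1,\alpha}_{\mathrm{loc}}$ metric on an open subset of $\IR^m$, and let $\Phi$ be a chart on this set with $\tilde g\in\C^{1,\alpha}_{\mathrm{loc}}$. Then $\Phi\in\C^{2,\alpha}_{\mathrm{loc}}$, and the functions
\begin{equation}\label{theta}
\theta_k:=(\tilde\Gamma_{ab,c}\circ\Phi)\,\partial_k\Phi^a\,\partial_1\Phi^b\,\partial_2\Phi^c,\qquad k=1,2,
\end{equation}
satisfy
$$
\curl(\theta)-\tfrac12\big(\partial_1^2g_{22}-2\partial_1\partial_2g_{12}+\partial_2^2g_{11}\big)\in\C^{0,\alpha}_{\mathrm{loc}}.
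$$
\end{Lemma}

\begin{proof}
Differentiating $g_{ij}=(\tilde g_{bc}\circ\Phi)\partial_i\Phi^b\partial_j\Phi^c$ gives, almost everywhere,
\begin{equation}\label{law}
\Gamma_{ki,j}=(\tilde\Gamma_{ab,c}\circ\Phi)\,\partial_k\Phi^a\partial_i\Phi^b\partial_j\Phi^c+(\tilde g_{bc}\circ\Phi)\,\partial_j\Phi^c\,\partial_k\partial_i\Phi^b.
\end{equation}
The matrix $\big((\tilde g_{bc}\circ\Phi)\partial_j\Phi^c\big)_{b,j}$ is invertible, so (\ref{law}) can be solved for $\partial^2\Phi$. This shows first that $\Phi\in\C^2$, and then that $\Phi\in\C^{2,\alpha}_{\mathrm{loc}}$.

Take $i=1$ and $j=2$. Then (\ref{law}) reads $\Gamma_{k1,2}=\theta_k+\sigma_b\,\partial_k\tau^b$, where $\sigma_b:=(\tilde g_{bc}\circ\Phi)\partial_2\Phi^c$ and $\tau^b:=\partial_1\Phi^b$ are $\C^{1,\alpha}_{\mathrm{loc}}$. By smooth approximation, the curl of the last term is
$$
\partial_1\sigma_b\,\partial_2\tau^b-\partial_2\sigma_b\,\partial_1\tau^b\in\C^{0,\alpha}_{\mathrm{loc}}.
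$$
It remains to insert $\Gamma_{21,2}=\frac12\partial_1g_{22}$ and $\Gamma_{11,2}=\partial_1g_{12}-\frac12\partial_2g_{11}$.
\end{proof}

\begin{Proposition}\label{reduction}
On an open set $\Omega\subset\IR^m$, consider a metric
$$
g=g_0+\chi(x)\,u(x_1,x_2)\,(\Id x_1^2+\Id x_2^2),
$$
where $g_0$ and $\chi$ are smooth, $\chi>0$, $u\in\C^{1,1/2}_{\mathrm{loc}}(\IR^2)$, and $\Delta u=f$ is bounded. Let $\Phi$ be a chart on a nonempty open subset of $\Omega$ with $\tilde g\in\C^{1,1/2}_{\mathrm{loc}}$. Then there are a disc $B$ in the projection of $\Omega$ to $\IR^2$, a continuous $v:B\to\IR^2$, and a constant $C$, such that $\curl(v)-f\in\C^{0,1/2}(B)$ and
$$
\osc(v,t)\leq C\big(\osc(\partial\tilde g,Ct)+t\big),\qquad \|\partial v\|_p\leq C\big(\|\partial^2\tilde g\|_p+1\big)
$$
for all $t>0$ and $p\geq1$.
\end{Proposition}

\begin{proof}
Choose a product $B\times B'\subset\IR^2\times\IR^{m-2}$ of balls which is relatively compact in the domain of $\Phi$. On this set, Lemma \ref{invariant} shows that modulo $\C^{0,1/2}$ one has
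$$
\curl(\theta)\equiv\tfrac12\Delta(\chi u)\equiv\tfrac12\chi f,\qquad\text{hence}\qquad \curl(2\theta/\chi)\equiv f.
$$
Let $v$ be the average of $2\theta/\chi$ over $B'$, or $v:=2\theta/\chi$ if $m=2$. The estimates follow from (\ref{theta}), since $\Phi$ is a $\C^2$ diffeomorphism near the closure of $B\times B'$.
\end{proof}

\section{An endpoint inequality and optimal charts on surfaces}\label{positive}

In this section we work on $\IR^2$. Let $\mathscr S$ be the Euclidean space of real arrays $A=(A_{kl,ij})$, with indices in $\{1,2\}$, which are symmetric in $k,l$ and in $i,j$. For a vector field $X$ and a function $V$, define the $\mathscr S$-valued function
$$
\mathscr D(X,V)_{kl,ij}:=\partial_k\partial_l\big(\partial_iX_j+\partial_jX_i-2V\delta_{ij}\big).
$$
The bracket is the linearization of the inverse of the metric $\mathrm{e}^{2V}(\Id x_1^2+\Id x_2^2)$, written in the coordinates $x+X(x)$.

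\begin{Proposition}\label{endpoint}
There is an absolute constant $C$ with the following property. For every $A\in\mathscr S$ and every real $V\in\Cc(\B_1)$, there is an $X\in\Cc(\B_2,\IR^2)$ such that
$$
\big\|\langle A,\mathscr D(X,V)\rangle\big\|_\infty\leq C|A|\,\|\Delta V\|_\infty,\qquad \|X\|_{\C^4}\leq C\|V\|_{\C^6}.
$$
\end{Proposition}

\begin{proof}
Define the homogeneous polynomials
$$
a_{ij}(\xi):=\sum_{k,l}A_{kl,ij}\xi_k\xi_l,\qquad P_j:=2\sum_i\xi_ia_{ij},\qquad Q:=2(a_{11}+a_{22}).
$$
Then
\begin{equation}\label{symbol}
\langle A,\mathscr D(X,V)\rangle=P_1(\partial)X_1+P_2(\partial)X_2-Q(\partial)V.
\end{equation}
Write $Q=\lambda|\xi|^2+Q_0$ with $Q_0$ trace-free. We measure polynomials by the Euclidean norm of their coefficients, so that $|\lambda|+|P_1|+|P_2|\leq C|A|$.

Suppose that $P_1=P_2=0$. Then $a_{12}$ is divisible by $\xi_1$ and by $\xi_2$, and it follows that
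$$
(a_{11},a_{12},a_{22})=c\,(\xi_2^2,-\xi_1\xi_2,\xi_1^2)
$$
for some $c\in\IR$. Hence $Q_0=0$, and we can take $X=0$. This also shows that the linear map $A\mapsto Q_0$ factors through $A\mapsto(P_1,P_2)$. Therefore, for every $A$,
$$
|Q_0|\leq C\max(|P_1|,|P_2|).
$$

In the remaining case, choose $j$ with $|P_j|>0$ maximal, and put
$$
P:=P_j/|P_j|,\qquad F:=Q_0(\partial)V/|P_j|.
$$
Thus $F$ is a combination of second derivatives of $V$ with coefficients bounded by $C$. Since $P$ is a cubic form in two variables, we can factor
$$
P(\partial)=c\,L_1L_2L_3,
$$
where each $L_i$ is a constant complex vector field of norm one. From $|P|=1$ we get $|c|\geq1/C$.

Let $E_i,\varrho_i$ be the measures which Lemma \ref{fundamental} provides for $L=L_i$ and $R=10^i$. They have total variation at most $C$, the support of $\varrho_i$ lies in $\{10^i\leq|x|\leq2\cdot10^i\}$, and
\begin{equation}\label{Ei}
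L_iE_i=\delta_0+\varrho_i,\qquad \|E_i*F\|_\infty\leq C\|\Delta V\|_\infty.
\end{equation}
Set $Z:=E_1*E_2*E_3*F$. Then $Z$ is smooth and $\|Z\|_{\C^4}\leq C\|V\|_{\C^6}$. A convolution of one or more distinct $\varrho_i$ is supported in $\{|x|\geq10\}$, so that
$$
L_1L_2L_3Z=F\qquad\text{on }\B_2.
$$
Now let $I$ be a proper subset of $\{1,2,3\}$, possibly empty, and let $k\notin I$. Then $(\prod_{i\in I}L_i)Z$ is the convolution of $E_k*F$ with a measure of total variation at most $C$. By (\ref{Ei}),
\begin{equation}\label{lower}
\Big\|\Big(\prod_{i\in I}L_i\Big)Z\Big\|_\infty\leq C\|\Delta V\|_\infty.
\end{equation}

Fix a real $\zeta\in\Cc(\B_2)$ with $\zeta=1$ on $\B_1$. In the Leibniz expansion of $L_1L_2L_3(\zeta Z)$, the term without derivatives of $\zeta$ is $\zeta F=F$. All the other terms are controlled by (\ref{lower}). Since $P$ and $F$ are real, the function $Y:=\mathrm{Re}(\zeta Z/c)$ satisfies
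$$
\|P(\partial)Y-F\|_\infty\leq C\|\Delta V\|_\infty,\qquad\|Y\|_{\C^4}\leq C\|V\|_{\C^6}.
$$
Take $X_j:=Y$, and let the other component of $X$ vanish. Then (\ref{symbol}) equals $|P_j|(P(\partial)Y-F)-\lambda\Delta V$, and the claim follows.
\end{proof}

We now glue these local corrections. The result is a quantitative version of Theorem \ref{optimal}.

\begin{Theorem}\label{plane}
Let $u\in\C^1(\IR^2)$ have compact support, with $\|u\|_{\C^1}+\|\Delta u\|_\infty\leq K$. Then there is a $\C^2$ diffeomorphism $\Phi$ of $\IR^2$ whose Jacobian matrix $J$ satisfies $|J-I|\leq1/2$ and $|\partial J|\leq1$, and such that $G:=\mathrm{e}^{-2u}JJ^{\mathrm T}$ satisfies
$$
\osc(\partial G,t)\leq C(K)\,\omega(t)\qquad\text{for all }0<t\leq1/100.
$$
\end{Theorem}

\begin{proof}
All constants in this proof depend only on $K$. Put
$$
\ell_n:=(n!)^{-1/12},\qquad n\geq1.
$$
Note that $\ell_{n+1}\leq2^{-1/12}\ell_n$, and that $\ell_n$ decays faster than any power of $n$.

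\emph{Step 1: Decomposition of $u$.} Let $\rho\in\Cc(\B_1)$ be radial and nonnegative with integral one. Put $\rho_n:=\ell_n^{-2}\rho(\cdot/\ell_n)$ and $u_n:=u*\rho_n$. By the mean value property, the Newtonian potential $\kappa$ of $\rho-\delta_0$ has compact support, so $\kappa\in\W^{1,1}(\IR^2)$. Since $u_n-u=\kappa(\cdot/\ell_n)*\Delta u$, we have
\begin{equation}\label{moll}
\|u_n-u\|_\infty\leq C\ell_n^2,\qquad\|\partial(u_n-u)\|_\infty\leq C\ell_n.
\end{equation}
The function
$$
w_n:=u_{n+1}-u_n=(u-u_n)*\rho_{n+1}-(u-u_{n+1})*\rho_n
$$
therefore satisfies $|w_n|\leq C\ell_n^2$, $|\partial w_n|\leq C\ell_n$, $|\Delta w_n|\leq C$, and
\begin{equation}\label{wn}
\|\partial^kw_n\|_\infty\leq C\ell_n^2\ell_{n+1}^{-k}\leq C\sqrt n\,\ell_n^{2-k},\qquad0\leq k\leq6.
\end{equation}
Fix $\chi\in\Cc(\B_1)$ whose translates by $\mathbb Z^2$ sum to one. For $z\in\ell_n\mathbb Z^2$, let
$$
V_{n,z}(y):=\ell_n^{-2}\chi(y)\,w_n(z+\ell_ny).
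$$
Then $w_n(x)=\ell_n^2\sum_zV_{n,z}((x-z)/\ell_n)$, and
\begin{equation}\label{V}
\|\Delta V_{n,z}\|_\infty\leq C,\qquad\|V_{n,z}\|_{\C^6}\leq C\sqrt n.
\end{equation}

\emph{Step 2: Construction of $\Phi$.} We define smooth maps $\Phi_n$, $n\geq n_0$, with Jacobian matrices $J_n$. We start from $\Phi_{n_0}:=\mathrm{id}$, where $n_0$ is chosen below. Suppose that $\Phi_n$ is given and $|J_n-I|\leq1/2$. Define $H_n:\IR^2\to\mathscr S$ by the symmetric matrices
$$
(H_n)_{kl}:=J_n^{-1}\partial_k\partial_lJ_n+\big(J_n^{-1}\partial_k\partial_lJ_n\big)^{\mathrm T}-2(\partial_k\partial_lu_n)I.
$$
Let $X_{n,z}$ be the vector field given by Proposition \ref{endpoint} for
$$
A=H_n(z),\qquad V=V_{n,z},
$$
and set
$$
\Phi_{n+1}(x):=\Phi_n(x)+\ell_n^3\sum_{z\in\ell_n\mathbb Z^2}J_n(z)\,X_{n,z}\Big(\frac{x-z}{\ell_n}\Big).
$$
The supports of the summands have bounded intersection multiplicity. So (\ref{V}) gives a constant $C_1$, independent of $n_0$, with
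\begin{equation}\label{incr}
\|\partial^k(\Phi_{n+1}-\Phi_n)\|_\infty\leq C_1\sqrt n\,\ell_n^{3-k},\qquad0\leq k\leq4.
\end{equation}
Fix $n_0=n_0(K)\geq2$ such that $C_1\sum_{n\geq n_0}\sqrt n\,\ell_n\leq1/2$. By induction, $|J_n-I|\leq1/2$ and $|\partial J_n|\leq1$ for all $n$, so the construction never stops. The maps $\Phi_n$ converge in $\C^2$ to a map $\Phi$ whose Jacobian $J$ obeys the same bounds. In particular, $\Phi$ is a diffeomorphism of $\IR^2$. Furthermore,
\begin{equation}\label{tail}
\|J-J_n\|_{\C^1}\leq C\sqrt n\,\ell_n.
\end{equation}

\emph{Step 3: The numbers $M_n:=\|H_n\|_\infty$ grow at most linearly.} Summing (\ref{wn}) and (\ref{incr}) gives
$$
|\partial^2J_n|+|\partial^2u_n|\leq Cn^{3/2},\qquad|\partial^3J_n|+|\partial^3u_n|\leq C\sqrt n/\ell_n.
$$
Consequently,
\begin{equation}\label{slow}
|\partial H_n|\leq C\sqrt n/\ell_n.
\end{equation}
Let $D_z(x):=\mathscr D(X_{n,z},V_{n,z})((x-z)/\ell_n)$. This function vanishes for $|x-z|\geq2\ell_n$. By Proposition \ref{endpoint} and (\ref{V}),
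\begin{equation}\label{orth}
|D_z|\leq C\sqrt n,\qquad|\langle H_n(z),D_z\rangle|\leq CM_n.
\end{equation}

Write $H_{n+1}=H_n+\sum_zD_z+e_n$, and let $X_{n,z}'$ denote the Jacobian matrix of $X_{n,z}$. By the definitions, $(e_n)_{kl}(x)$ is the sum of the matrix
\begin{align*}
&\big(J_{n+1}(x)^{-1}-J_n(x)^{-1}\big)\,\partial_k\partial_lJ_n(x)\\
&\qquad+\sum_z\big(J_{n+1}(x)^{-1}J_n(z)-I\big)\,(\partial_k\partial_lX'_{n,z})\Big(\frac{x-z}{\ell_n}\Big)
\end{align*}
and its transpose. We have $|J_{n+1}-J_n|\leq C\sqrt n\,\ell_n^2$, and $|J_n(x)-J_n(z)|\leq2\ell_n$ for the points $z$ that contribute. Hence $|e_n|\leq Cn^2\ell_n\leq C$.

By (\ref{slow}) and (\ref{orth}), for all $x$ and $z$,
$$
|\langle H_n(x),D_z(x)\rangle|\leq CM_n+|H_n(x)-H_n(z)|\,|D_z(x)|\leq C(M_n+n).
$$
Expanding $|H_{n+1}(x)|^2$ and using the bounded multiplicity again, we arrive at
$$
M_{n+1}^2\leq M_n^2+C_2(M_n+n).
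$$
Let $C_3:=\max(1,C_2,M_{n_0})$. If $M_n\leq C_3n$, then the right hand side is at most $C_3^2(n^2+2n)$. By induction, $M_n\leq C_3n$ for all $n\geq n_0$.

\emph{Step 4: The modulus of continuity.} Let $G_n:=\mathrm{e}^{-2u_n}J_nJ_n^{\mathrm T}$. Since $u_n$ and $J_n$ are bounded in $\C^1$, the product rule gives
$$
\big|\partial_k\partial_lG_n-\mathrm{e}^{-2u_n}J_n(H_n)_{kl}J_n^{\mathrm T}\big|\leq C.
$$
Thus $|\partial^2G_n|\leq Cn$. By (\ref{moll}) and (\ref{tail}), we also have $|\partial G-\partial G_n|\leq C\sqrt n\,\ell_n$. If $n>n_0$ and $\ell_n\leq t<\ell_{n-1}$, it follows that
$$
\osc(\partial G,t)\leq Cnt+C\sqrt n\,\ell_n\leq Cnt.
$$
Here $\log(1/t)\geq\frac1{12}\log((n-1)!)\geq C^{-1}n\log n$, which for $t\leq1/100$ yields $nt\leq C\omega(t)$. For $t\geq\ell_{n_0}$ it suffices that $\partial G$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{optimal}]
By the Korn--Lichtenstein theorem \cite{Ch} and Schauder regularity, a $\C^{1,\alpha}$ Riemannian metric on a surface has isothermal coordinates of class $\C^{2,\alpha}$ around every point. In these coordinates $g=\mathrm{e}^{2u}(\Id x_1^2+\Id x_2^2)$ with $u\in\C^{1,\alpha}$. The Gauss curvature is $-\mathrm{e}^{-2u}\Delta u$, so $\Delta u$ is locally bounded.

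Multiply $u$ by a cut-off function which equals one near the given point, and apply Theorem \ref{plane}. Near that point, the coefficients of $g$ in the chart $\Phi$ are $\tilde g=G^{-1}\circ\Phi^{-1}$. The matrix $G$ is uniformly positive definite and bounded in $\C^1$, the derivative of $\Phi^{-1}$ is bounded and Lipschitz, and $t\leq\omega(t)$. The chain rule now gives $\osc(\partial\tilde g,t)=O(\omega(t))$.
\end{proof}

Harmonic coordinates cannot be used in Theorem \ref{optimal}, as the classical counterexample to $\mathrm{CZ}(\infty)$ shows:

\begin{Example}
Let $u=x_1x_2\log|x|$, so that $\Delta u=4x_1x_2/|x|^2$. Then $g=\mathrm{e}^{2u}(\Id x_1^2+\Id x_2^2)$ has bounded curvature, while $\partial_2u(t,0)=t\log t$ for $t>0$. The $g$-harmonic functions are the Euclidean ones, so every harmonic chart is a smooth function of $x$. Hence no harmonic chart around the origin satisfies $\osc(\partial\tilde g,t)=o(t\log(1/t))$.
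\end{Example}

\section{Proof of Theorem \ref{counter}}\label{model}

In view of Proposition \ref{reduction}, we need a bounded $f$ for which $\curl(v)=f$ has no good solution. The idea is as follows. If the mean of $f$ changes across a thin vertical strip, then the change has to be carried by $\partial_1v_2$. If it changes across a thin horizontal strip, then $\partial_1v_2$ does not notice. By raising $f$ in the first way and lowering it in the second, we keep $f$ bounded while $\partial_1v_2$ accumulates.

\begin{Lemma}\label{strips}
For every open disc $B\subset\IR^2$ there is a measurable $f_B:\IR^2\to[-1,2]$ with the following property. Let $v:B\to\IR^2$ satisfy $\osc(v,t)=O(t\log(1/t))$ and
$$
\curl(v)=f_B+w_1+w_2,
$$
where $\|w_1\|_\infty\leq1/8$ and $w_2$ is continuous on $B$. Then
$$
\limsup_{t\to0}\frac{\osc(v,t)}{\omega(t)}>0,\qquad\limsup_{p\to\infty}\frac{\|\partial v\|_p}{p}>0.
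$$
\end{Lemma}

\begin{proof}
All rectangles will have sides parallel to the axes, and their boundaries are ignored in the definition of $f_B$. Fix a closed square in $B$, of side $s_1$. We call it the square of stage $1$, and put $f_B:=0$ outside it. Let $s_{n+1}:=s_n/(2n^4)$. Each square of stage $n$ has side $s_n$ and is treated as follows:
\begin{itemize}
\item Cut it into $n^2$ vertical strips $S$ of width $s_n/n^2$. Put $f_B:=-1$ on the right half of each $S$, and call the left half $S'$.
\item Cut each $S'$ into $n^4$ cells $T$ of width $s_n/(2n^2)$ and height $s_n/n^4$. Put $f_B:=2$ on the upper half of each $T$, and call the lower half $T'$.
\item Cut each $T'$ into $n^2$ squares of side $s_{n+1}$. These are squares of stage $n+1$.
\end{itemize}
The union $\Sigma_n$ of the squares of stage $n$ has area $4^{1-n}s_1^2$, so $f_B$ is defined almost everywhere. The values assigned in the treatment of any one square have integral zero. Hence $f_B$ has mean $0$ on each square of each stage, mean $0$ on each $S$, and mean $1$ on each $S'$. Moreover,
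\begin{equation}\label{sn}
\log(1/s_n)\sim4n\log n,\qquad\omega(s_n)/s_n\sim4n.
\end{equation}

For a rectangle $R=[x_-,x_+]\times[y_-,y_+]\subset B$, put
\begin{align*}
a(R)&:=\frac1{|R|}\int_{y_-}^{y_+}\big(v_2(x_+,y)-v_2(x_-,y)\big)\,\Id y,\\
b(R)&:=\frac1{|R|}\int_{x_-}^{x_+}\big(v_1(x,y_+)-v_1(x,y_-)\big)\,\Id x.
\end{align*}
By Green's formula, applied to mollifications of $v$, the mean of $\curl(v)$ on $R$ is $a(R)-b(R)$. If $R$ is cut into congruent rectangles, then $a(R)$ is the average of their values of $a$.

Let $a_n$ be the average of $a$ over the squares of stage $n$, and consider the strips and cells in these squares. The numbers $b(S)$ and $b(S')$ are two means of the same function of $x$, whose oscillation is at most $2\,\osc(v,s_n/n^2)/s_n$. The same reasoning, with the variables exchanged, applies to $a(T)$ and $a(T')$. Thus
$$
|b(S')-b(S)|\leq\frac{2\,\osc(v,s_n/n^2)}{s_n},\qquad|a(T')-a(T)|\leq\frac{4n^2\,\osc(v,s_n/n^4)}{s_n}.
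$$
By (\ref{sn}) and the assumption on $v$, both bounds are $O(n^{-1}\log n)$.

Let $n$ be so large that both bounds are at most $1/16$, and that $w_2$ oscillates by at most $1/8$ on each square of stage $n$. The mean of $\curl(v)$ on $S'$ then exceeds its mean on $S$ by at least $1-\frac14-\frac18=\frac58$. Therefore
$$
a(S')\geq a(S)+\tfrac9{16},\qquad a(T')\geq a(T)-\tfrac1{16}.
$$
Averaging over all strips and cells gives $a_{n+1}\geq a_n+1/2$. Hence $a_n\geq n/2-C$ for all $n$.

On the one hand, $a_n\leq\osc(v,s_n)/s_n$ by the definition of $a$. With (\ref{sn}), this proves the first claim. On the other hand, if $\partial v\in\IL^n$, then $a_n$ is the mean of $\partial_1v_2$ on $\Sigma_n$, and so
$$
a_n\leq|\Sigma_n|^{-1/n}\|\partial v\|_n\leq C\|\partial v\|_n.
$$
This proves the second claim.
\end{proof}

Baire's theorem spreads this behaviour over all discs. Let $\mathbb D$ denote the open unit disc.

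\begin{Lemma}\label{baire}
\emph{a)} There is an $f\in\IL^\infty(\mathbb D)$ with the following property. On no disc $B\subset\mathbb D$ is there a continuous $v$ such that $\curl(v)-f$ is continuous and either $\osc(v,t)=o(\omega(t))$ or $\|\partial v\|_p=o(p)$.\\
\emph{b)} There is an $f\in\C(\overline{\mathbb D})$ such that on no disc $B\subset\mathbb D$ is there a Lipschitz $v$ with $\curl(v)-f\in\C^{0,1/2}(B)$.
\end{Lemma}

\begin{proof}
It is enough to consider the countably many discs with rational centre and radius.

a) Fix $B$. Let $\mathscr Y_B$ and $\mathscr Z_B$ be the sets of those $f\in\IL^\infty(\mathbb D)$ which admit on $B$ a field $v$ of the first and of the second kind, respectively. Both are linear subspaces.

Fields of either kind satisfy $\osc(v,t)=O(t\log(1/t))$. For the second kind, take $p=\log(1/t)$ in Morrey's inequality
$$
\osc(v,t)\leq C\,t^{1-2/p}\|\partial v\|_p,
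$$
whose constant on $B$ is uniform in $p\geq4$. By Lemma \ref{strips}, neither subspace meets the ball of radius $1/8$ about $f_B$. Their closures are thus proper subspaces, and so are nowhere dense. By Baire's theorem, some $f$ lies outside all the $\mathscr Y_B$ and $\mathscr Z_B$.

b) For $N\in\mathbb N$, let $\mathscr Y_{B,N}$ be the set of those $f\in\C(\overline{\mathbb D})$ which on $B$ are the curl of an $N$-Lipschitz field. This set is convex and symmetric, and it is closed by the Arzel\`a--Ascoli theorem. If it had an interior point, it would contain a ball about zero. The mollifications of $f_B$ would then be curls of uniformly Lipschitz fields on $B$. In the limit, $f_B$ would be the curl of a Lipschitz field, contrary to Lemma \ref{strips}.

So some $f$ lies outside all the $\mathscr Y_{B,N}$. Suppose that $\curl(v)=f+w$ on a disc, with $v$ Lipschitz and $w\in\C^{0,1/2}$. Solve $\Delta\varphi=w$ with $\varphi\in\C^2$. On a smaller disc, $v-(-\partial_2\varphi,\partial_1\varphi)$ is Lipschitz and has curl $f$, a contradiction.
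\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
Take $f$ from the corresponding part of Lemma \ref{baire}, extend it by zero, and let $u$ be its Newtonian potential. Let $u^j$ be the mollification of $u$ at scale $1/j$, and put $u^\infty:=u$. Then $u^j\to u$ in $\W^{2,p}_{\mathrm{loc}}$ for all $p<\infty$, and $\|\Delta u^j\|_\infty\leq\|f\|_\infty$.

Choose open sets $U_1,U_2,\dots\subset M$ with disjoint closures and dense union, such that each $\overline{U_k}$ is the closed unit ball of some smooth coordinate system $x$. Let $\chi$ be a smooth function on $\IR^m$ which is positive on $\B_1$ and zero elsewhere. For $j\in\mathbb N\cup\{\infty\}$, define a tensor $h_k^j$ on $M$ by
$$
h_k^j:=\chi(x)\,u^j(x_1,x_2)\,(\Id x_1^2+\Id x_2^2)\quad\text{on }U_k,\qquad h_k^j:=0\quad\text{elsewhere}.
$$

Insert $g_0+\delta h_k^j$ into (\ref{curv}). Second derivatives of $u^j$ occur only when all four indices lie in $\{1,2\}$, and then only through $\pm\frac12\delta\chi\Delta u^j$. Hence there is a constant $C_k$ such that, for all small $\delta>0$ and all $j$,
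$$
\|\Rm(g_0+\delta h_k^j)-\Rm(g_0)\|_\infty\leq C_k\delta.
$$
Choose $\delta_k>0$ so small that, for all $j\leq\infty$, the tensor $g_0+\delta_kh_k^j$ has the signature of $g_0$ and
$$
\|\delta_kh_k^j\|_{\C^1}+\|\delta_kh_k^j\|_{\W^{2,k}}+\|\Rm(g_0+\delta_kh_k^j)-\Rm(g_0)\|_\infty\leq2^{-k}\varepsilon.
$$
Define
$$
g_j:=g_0+\sum_{k\leq j}\delta_kh_k^j,\qquad g:=g_0+\sum_k\delta_kh_k^\infty.
$$
The $g_j$ are smooth metrics which satisfy (\ref{close}), and $g_j\to g$ in every $\W^{2,p}$. Since the supports are disjoint,
$$
\Rm(g)=\Rm(g_0)+\sum_k\big(\Rm(g_0+\delta_kh_k^\infty)-\Rm(g_0)\big),
$$
and the series converges uniformly. So $\|\Rm(g)-\Rm(g_0)\|_\infty\leq\varepsilon$. In case b), the function $\chi f$ is continuous, and hence so is $\Rm(g)$.

The domain of any chart meets some $U_k$, and on $U_k$ the metric $g$ has the form considered in Proposition \ref{reduction}. In case a), suppose that one of the conditions (\ref{better}) holds. Then $\tilde g\in\C^{1,1/2}_{\mathrm{loc}}$. Since $t=o(\omega(t))$ and $\omega(Ct)=O(\omega(t))$, Proposition \ref{reduction} gives a field $v$ which is excluded by Lemma \ref{baire} a). In case b), if $\tilde g$ were $\C^{1,1}$, then the same proposition would give a Lipschitz field excluded by Lemma \ref{baire} b).
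\end{proof}

\section{Pinched spheres and spacetimes}\label{appl}

Theorem \ref{counter} has a consequence which involves smooth metrics only. The $\C^{1,\alpha}$ bounds behind the Cheeger--Gromov theorem cannot be upgraded to $\C^2$ bounds by any choice of charts, even for almost round spheres.

\begin{Corollary}
Let $m\geq2$ and $\eta>0$. There are smooth Riemannian metrics $g_j$ on $\mathbb S^m$, which are $\eta$-close in $\C^1$ to the round metric and have sectional curvatures in $[1-\eta,1+\eta]$, with the following property. For any $r,N>0$, only finitely many $j$ admit a smooth embedding $\psi_j:\B_r\to\mathbb S^m$ with
$$
\psi_j^*g_j\geq N^{-1}(\delta_{ab}),\qquad\|\psi_j^*g_j\|_{\C^2(\B_r)}\leq N.
$$
\end{Corollary}

\begin{proof}
Apply Theorem \ref{counter} a) to the round metric, with $\varepsilon$ small. Suppose that $\psi_j$ exists for infinitely many $j$. The differentials of the $\psi_j$ and their inverses are uniformly bounded. After passing to a subsequence and decreasing $r$, all the images lie in a compact subset of one smooth coordinate patch.

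The $g_j$ are bounded in $\C^{1,1/2}$, so (\ref{law}), applied to $\psi_j$, bounds these maps in $\C^{2,1/2}$. A subsequence converges in $\C^2$ to a local diffeomorphism $\psi$, and $\psi^*g=\lim\psi_j^*g_j$ is $\C^{1,1}$. A local inverse of $\psi$ is a chart which contradicts Theorem \ref{counter}.
\end{proof}

Finally, we apply Theorem \ref{counter} b) to a flat Lorentzian $4$-torus and pass to the universal cover:

\begin{Corollary}
There are Lorentzian metrics on $\IR^4$, arbitrarily close in $\C^1$ to the Minkowski metric, whose curvature tensor is continuous and arbitrarily small, and which are not $\C^{1,1}$ in any chart around any point.
\end{Corollary}

\begin{Remark}
It follows that the regularization theorem of \cite{RT2} does not extend to $p=\infty$. Our metrics are not required to solve the Einstein--Euler equations, so we make no claim about the narrower question for shock wave solutions of that system.
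\end{Remark}

\appendix

\section{Fundamental solutions of planar vector fields}

The Cauchy kernels of $\partial_1+i\epsilon\partial_2$ do not have uniformly bounded local mass as $\epsilon\to0$. Multiplying by a holomorphic weight, as is customary for the $\bar\partial$-equation on a strip, removes this defect.

\begin{Lemma}\label{fundamental}
For every $R\geq1$ there is a $C=C(R)$ with the following property. Let $L=a_1\partial_1+a_2\partial_2$ with $a\in\mathbb C^2$, $|a|=1$. Then there are compactly supported complex measures $E,\varrho$ on $\IR^2$, of total variation at most $C$, such that
$$
LE=\delta_0+\varrho,\qquad\mathrm{supp}(\varrho)\subset\{R\leq|x|\leq2R\},
$$
and
\begin{equation}\label{EV}
\|E*\partial^2V\|_\infty\leq C\|\Delta V\|_\infty\qquad\text{for all }V\in\Cc(\B_1).
\end{equation}
\end{Lemma}

\begin{proof}
Multiplying $a$ by a unimodular number, we may assume that $a_1^2+a_2^2\geq0$. This means that $\mathrm{Re}(a)\perp\mathrm{Im}(a)$ and $|\mathrm{Re}(a)|\geq|\mathrm{Im}(a)|$. After an orthogonal change of variables and division by $|\mathrm{Re}(a)|\in[2^{-1/2},1]$, we have
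$$
L=\partial_1+i\epsilon\partial_2,\qquad0\leq\epsilon\leq1.
$$

If $\epsilon=0$, let $E^0$ be the length measure on the positive $x_1$-axis. If $\epsilon>0$, put $y:=x_2/\epsilon$ and $z:=x_1+iy$, so that $L=2\partial_{\bar z}$, and let $E^0$ be the measure
$$
E^0:=\frac{\mathrm{e}^{z^2}}{2\pi z}\,\Id x_1\,\Id y.
$$
In both cases $LE^0=\delta_0$. Since $|\mathrm{e}^{z^2}|=\mathrm{e}^{x_1^2-y^2}$, the total variation of $E^0$ on $\{|x_1|\leq2R\}$ is at most $C(R)$, independently of $\epsilon$. Take a radial $\eta\in\Cc(\B_{2R})$ with $\eta=1$ on $\B_R$, and set
$$
E:=\eta E^0,\qquad\varrho:=(L\eta)E^0.
$$
It remains to prove (\ref{EV}).

If $\epsilon\geq1/2$, then $E$ has a density bounded by $C/|x|$ and supported in $\B_{2R}$. This density is bounded in $\IL^{3/2}$, so (\ref{EV}) follows from H\"older's inequality and (\ref{cz3}).

If $\epsilon\leq1/2$, we use the identities
$$
\partial_2^2=\frac{\Delta-L(\partial_1-i\epsilon\partial_2)}{1-\epsilon^2},\qquad\partial_1^2=\Delta-\partial_2^2,\qquad\partial_1\partial_2=L\partial_2-i\epsilon\partial_2^2.
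$$
They show that $\partial_k\partial_l=c\Delta+LL'$, where the number $c$ and the coefficients of the constant vector field $L'$ are bounded by an absolute constant. Hence
$$
E*\partial_k\partial_lV=c\,E*\Delta V+(\delta_0+\varrho)*L'V,
$$
and (\ref{cz3}) again gives (\ref{EV}).
\end{proof}

\end{document}
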